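\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Id}{\mathrm I}
\newcommand{\dv}{\operatorname{div}_G}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cA}{\mathscr A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
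\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fd}{\mathfrak d}
\newcommand{\dS}{\dot S^1}

\title{Positive entire solutions of the\\ Yamabe equation on H-type groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every positive entire solution of the Yamabe equation on an H-type group is a standard bubble. No assumption on energy, decay or symmetry is made, and the Clifford module is arbitrary. In particular, the conjecture of Garofalo and Vassilev holds on every H-type group. The same argument excludes positive entire solutions in the whole subcritical range. The proof extends a solution to the Siegel domain by an envelope that solves a homogeneous equation of Monge-Amp\`ere type.
\end{abstract}

\section{Introduction and main results}

Let $G=V\times Z$ be a group of Heisenberg type in the sense of Kaplan \cite{Kaplan}, with $m=\dim V\geq2$, $n=\dim Z\geq1$ and homogeneous dimension $Q=m+2n$. It is determined by linear maps $J_1,\dots,J_n$ of the Euclidean space $V$ such that
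\[
J_\alpha^*=-J_\alpha,\qquad J_\alpha J_\beta+J_\beta J_\alpha=-2\delta_{\alpha\beta}\Id .
\]
The product is $(x,t)(x',t')=(x+x',t+t'+[x,x']/2)$, where $[x,x']_\alpha=\ip{J_\alpha x}{x'}$. We denote the identity by $e$ and put $\delta_\lambda(x,t)=(\lambda x,\lambda^2t)$. The left-invariant operators we use are
\[
X_i=\partial_{x_i}+\frac12\sum_\alpha(J_\alpha x)_i\partial_{t_\alpha},\qquad
\nabla_G=(X_1,\dots,X_m),\qquad \Delta_G=\sum_iX_i^2 .
\]
We study the equation
\begin{equation}\label{eq:main}
-\Delta_Gu=\kappa u^p\quad\text{in }G,\qquad
\kappa=\frac{m(Q-2)}4,\qquad 1<p\leq p_*=\frac{Q+2}{Q-2}.
\end{equation}
For $p=p_*$ this is the Yamabe equation. It has the explicit solution \cite{GV01}
\[
U=D^{-(Q-2)/4},\qquad D=\Bigl(1+\frac{|x|^2}4\Bigr)^2+|t|^2,
\]
and hence the family of bubbles
\[
\cM=\{U_{\lambda,\eta}:\lambda>0,\ \eta\in G\},\qquad
U_{\lambda,\eta}(g)=\lambda^{(Q-2)/2}U\bigl(\delta_\lambda(\eta^{-1}g)\bigr).
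\]

Write $\cE(u)=\int_G|\nabla_Gu|^2$, let $\dS(G)$ be the corresponding completion of $C_c^\infty(G)$, and set $2^*=p_*+1$. Q.~Yang \cite{QYang} showed that $U$ is an extremal of the Folland-Stein inequality $\cE(u)\geq S_G\norm u_{2^*}^2$. Z.~Yang \cite{ZYang} proved that all extremals are multiples of bubbles, together with nondegeneracy and stability. He also showed that solutions close to $\cM$ in energy lie in $\cM$. Garofalo and Vassilev \cite{GV01} conjectured that $\cM$ contains every positive solution of finite energy. This is the first of the two problems left open in \cite{ZYang}.

Apart from these results and results under symmetry assumptions, the conjecture was known on the groups of Iwasawa type. The Heisenberg case is due to Jerison and Lee \cite{JL}, the quaternionic case to Ivanov, Minchev and Vassilev \cite{IMV10,IMV23}, and the octonionic case to Lin \cite{Lin}. On the first Heisenberg group the energy assumption was removed by Catino, Li, Monticelli and Roncoroni \cite{CLMR}. In higher dimensions this was done by J.~Li \cite{Li} and, independently, by J.-H.~Li, Liu and Ma (see the account in \cite{LiShi}). Li and Shi \cite{LiShi} gave a proof without conditions at infinity on the quaternionic groups. To our knowledge, the conjecture was open on every H-type group outside the Iwasawa class.

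Our first result covers all H-type groups and all positive solutions.

\begin{theorem}\label{Thm1.1}
Let $G$ be any H-type group and let $p=p_*$. Every smooth positive solution of \eqref{eq:main} belongs to $\cM$.
\end{theorem}

The proof treats the subcritical exponents at the same time. On the Heisenberg groups the next statement is a theorem of Ma and Ou \cite{MaOu}.

\begin{theorem}\label{Thm1.2}
Let $G$ be any H-type group and let $1<p<p_*$. Then \eqref{eq:main} has no smooth positive solution.
\end{theorem}

These are the H-type counterparts of the theorems of Caffarelli, Gidas and Spruck \cite{CGS} and of Gidas and Spruck \cite{GS}.

Theorem~\ref{Thm1.1} also strengthens the stability theory. Let $\cF(u)=-\Delta_Gu-\kappa|u|^{p_*-1}u$. By \cite[Theorem~5.8]{ZYang}, there are $\varepsilon_G,C_G>0$ such that
\begin{equation}\label{eq:localres}
\dist_{\dS}(u,\cM)\leq C_G\norm{\cF(u)}_{(\dS)^*}\qquad\text{if }\dist_{\dS}(u,\cM)<\varepsilon_G .
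\end{equation}
The closeness assumption can now be dropped below the energy of two bubbles.

\begin{corollary}\label{Cor1.3}
Every nonzero $u\geq0$ in $\dS(G)$ with $\cF(u)=0$ belongs to $\cM$. Moreover, for each $E<2\cE(U)$ there is $C=C(G,E)$ such that all real $u\in\dS(G)$ with $\cE(u)\leq E$ satisfy
\[
\dist_{\dS}\bigl(u,\cM\cup(-\cM)\cup\{0\}\bigr)\leq C\norm{\cF(u)}_{(\dS)^*}.
\]
\end{corollary}

The proof does not use a Jerison-Lee identity for the horizontal Hessian. We regard $G$ as the boundary of the Siegel domain $G\times(0,\infty)$. There we introduce a cone of admissible functions, which are subharmonic along a family of affine $m$-planes. A bounded solution $u$ has a largest admissible extension $A$, and this extension has two properties. It is a supersolution of an equation $-\cL A=\kappa A^p$, and it solves a homogeneous determinant equation. The first property shows that a function $u^p\Theta$, built from the boundary derivatives of $A$, is a subsolution of the linearized equation, with a sum of squares $\fd$ as remainder. The second shows that $u^{2p}\Theta$ has integral zero, up to cutoff errors. Testing the first statement with $u$ then bounds $\fd$ by cutoff errors alone. Finally, $\fd$ vanishes only for bubbles.

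Several ingredients have precedents. On the Heisenberg group, the operator $\cL$ and its commutation with the complex Hessian were used by Liao and Zhou \cite{LiaoZhou} and by Xu and Yang \cite{XuYang} to study singular solutions. Those papers construct extensions with plurisubharmonic logarithm, and \cite{LiaoZhou} combines this with a decomposition into squares. Their constructions use the complex structure, which a general H-type group lacks. We use instead an envelope of the kind studied by Bedford and Taylor \cite{BT} and by Harvey and Lawson \cite{HL}. To dispense with assumptions at infinity, we follow the scheme of isolation and defect quantization in \cite{Li,LiShi}. The isolation step relies on the nondegeneracy theorem of \cite{ZYang}.

Section~\ref{Sec2} contains the local estimates and the isolation of $\cM$. Section~\ref{Sec3} constructs the envelope. Section~\ref{Sec4} estimates the defect $\fd$ and treats the case where it vanishes. The main results are proved in Section~\ref{Sec5}.

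\section{Local estimates and isolation of the bubbles}\label{Sec2}

From now on a \emph{solution} is a smooth positive solution of \eqref{eq:main}. Put
\[
b=\frac m2,\qquad k=\frac{Q-2}2,\qquad \ell=k+2=b+n+1,\qquad
\gamma=\frac2{p-1},\qquad N=2\gamma+4 .
\]
Then $\kappa=bk$, $p_*=\ell/k\leq3$ and $N\geq Q+2$. Constants $C$ depend only on $G$ and $p$, whereas $C_u$ may also depend on the solution. The gauge $\rho=(|x|^4/16+|t|^2)^{1/4}$ defines a metric $\rho(g^{-1}g')$ \cite{Cygan}. Its balls are $B_R(g)$, and $B_R=B_R(e)$. The \emph{rescalings} $g\mapsto\lambda^\gamma u(\eta\,\delta_\lambda g)$ of a solution are solutions.

The natural length scale of $u$ at $g$ is
\[
r(g)=\sup\{r>0:\ u\leq r^{-\gamma}\text{ on }B_r(g)\}\in(0,\infty).
\]
We have $u\leq r^{-\gamma}$ pointwise, and $\inf r>0$ if $u$ is bounded.

\begin{lemma}\label{Lem2.1}
\textup{(i)} For every solution $u$ and every product $X^I$ of $|I|$ horizontal fields,
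\begin{equation}\label{eq:deriv}
u\geq C^{-1}u(g),\qquad |X^Iu|\leq C_I\,u(g)\,r(g)^{-|I|}\qquad\text{on }B_{r(g)/2}(g).
\end{equation}
\textup{(ii)} Let $u_j$ be solutions with $\inf_j\sup_{B_2}u_j>0$. There are rescalings $\tilde u_j=\lambda_j^\gamma u_j(\eta_j\delta_{\lambda_j}\cdot)$ and radii $R_j\to\infty$ such that
\[
B_{\lambda_jR_j}(\eta_j)\subset B_j,\qquad \tilde u_j(e)=1,\qquad \tilde u_j\leq2^\gamma\ \text{ on }B_{R_j}.
\]
A subsequence of $\tilde u_j$ converges in $C^\infty_{\rm loc}(G)$ to a bounded solution.
\end{lemma}

\begin{proof}
For (i), rescale so that $g=e$ and $r(e)=1$. The potential $\kappa u^{p-1}$ is at most $\kappa$ on $B_1$. The Harnack inequality \cite{CGL} gives $C^{-1}\leq v\leq C$ on $B_{3/4}$ for $v=u/u(e)$. Since $-\Delta_Gv=cv^p$ with $0<c\leq\kappa$, the interior estimates of \cite{Folland} bound all derivatives of $v$ on $B_{1/2}$.

For (ii), let $\eta_j$ maximize $(j-\rho)^\gamma u_j$ on $\overline{B_j}$. Take $\lambda_j=u_j(\eta_j)^{-1/\gamma}$ and $R_j=(j-\rho(\eta_j))/(2\lambda_j)$. Maximality gives the three properties and $R_j\to\infty$. Part (i), applied along chains of balls, gives compactness and positivity of the limit.
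\end{proof}

For the rest of this section $p=p_*$. Up to nonzero constant factors, the derivatives of $\log U_{\lambda,\eta}$ at $(\lambda,\eta)=(1,e)$ are the components of
\[
\omega=D^{-1}\Bigl(\bigl(1+\tfrac14|x|^2\bigr)x-\textstyle\sum_\alpha t_\alpha J_\alpha x,\ \ 2t,\ \ 1-\rho^4\Bigr),\qquad|\omega|=1 .
\]
We use two results of \cite[Lemma~2.1 and Theorem~1.2]{ZYang}. The embedding $\dS(G)\subset L^2(D^{-1}\dd g)$ is compact. The solutions $v\in\dS(G)$ of $-\Delta_Gv=p_*\kappa D^{-1}v$ are exactly the linear combinations of the components of $U\omega$.

The next proof adapts the convex remainder argument of \cite{Li,LiShi}.

\begin{proposition}\label{Prop2.2}
Let $p=p_*$. If solutions $u_j$ converge locally uniformly to an element of $\cM$, then $u_j\in\cM$ for all large $j$.
\end{proposition}

\begin{proof}
We may assume that the limit is $U$. Let $\Gamma(g,g')=c\rho(g^{-1}g')^{2-Q}$ be the fundamental solution \cite{Kaplan}. By the Riesz representation and Liouville theorems \cite{BLU}, any solution $u$ equals $\kappa\int\Gamma(\cdot,g')u(g')^p\dd g'$ plus a nonnegative constant. The constant is zero, since otherwise the integral diverges. Thus $M_R=\int_{B_R}u^p$ satisfies $u\geq cR^{2-Q}M_R$ on $B_R$. Integrating the $p$th power gives $M_R\leq CR^k$, and a dyadic sum gives
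\[
\int_{G\setminus B_R}Uu^p\leq CR^{-k}.
\]
Since $U^pu\leq U^{p+1}+Uu^p$, we obtain $U^pu_j\to U^{p+1}$ in $L^1(G)$.

It follows that $\int U_{\lambda,\eta}^pu_j\to\int U_{\lambda,\eta}^pU$ locally uniformly in $(\lambda,\eta)$. By H\"older's inequality the limit has a strict maximum at $(1,e)$. Hence $\int U_{\lambda,\eta}^pu_j$ has critical points tending to $(1,e)$. After rescaling $u_j$, we may therefore assume also that $\int U^pu_j\,\omega=0$.

Put $\dd\pi=U^{p+1}\dd g$. Let $K$ be the operator with symmetric kernel $K(g,g')=\kappa\Gamma(g,g')/(U(g)U(g'))$ with respect to $\pi$. Then $K1=1$ and $pK\omega=\omega$, so $\int\omega\dd\pi=0$. Fix $1<q<Q/(Q-2)$. We claim that
\[
\sup_{g'}\int K(g,g')^q\dd\pi(g)<\infty .
\]
Let $\Lambda=1+\rho(g')$. Outside $B_{\Lambda/2}(g')$ we have $K(g,g')\leq C(1+\rho(g))^{Q-2}$, which lies in $L^q(\pi)$. The ball contributes at most $C\Lambda^{q(Q-2)-Q}$. This proves the claim. So $K$ maps $L^1$ to $L^q$ and $L^{q'}$ to $L^\infty$, and by interpolation some power $K^i$ is bounded from $L^1(\pi)$ to $L^2(\pi)$. By the two results quoted from \cite{ZYang}, $K$ is compact on $L^2(\pi)$, and $1-pK$ is boundedly invertible on the orthogonal complement of the components of $\omega$.

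Set $\phi=u_j/U-1$ and $f=(1+\phi)^p-1-p\phi\geq0$. Both lie in $L^1(\pi)$, and
\begin{equation}\label{eq:phi}
(1-pK)\phi=Kf,\qquad \int\phi\,\omega\dd\pi=0 .
\end{equation}
The function $\psi=(pK)^i\phi\in L^2(\pi)$ is orthogonal to $\omega$ and solves $(1-pK)\psi=(pK)^iKf$. Thus $\norm\psi_{L^2(\pi)}\leq C\norm f_{L^1(\pi)}$. Iterating \eqref{eq:phi} also gives $\norm{\phi-\psi}_{L^1(\pi)}\leq C\norm f_{L^1(\pi)}$. Therefore
\[
\norm\phi_{L^1(\pi)}\leq C\norm f_{L^1(\pi)} .
\]
Pairing \eqref{eq:phi} with $\omega$ gives $\int f\omega\dd\pi=0$. The last component of $\omega$ is at most $-1/2$ outside a fixed ball $B$, so $\norm f_{L^1(\pi)}\leq3\int_Bf\dd\pi$. On $B$ we have $f\leq C\phi^2$ for large $j$. Hence $\norm\phi_{L^1(\pi)}\leq C\sup_B|\phi|\,\norm\phi_{L^1(\pi)}$, which forces $\phi=0$ for large $j$.
\end{proof}

\section{An envelope in the Siegel domain}\label{Sec3}

\subsection{Admissible functions}

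Set $J_0=\Id$. The indices $\mu,\nu$ run over $0,\dots,n$, the indices $\alpha,\beta,\beta'$ run over $1,\dots,n$, and repeated indices are summed. For $\sigma\in\R^{n+1}$ put $J_\sigma=\sigma_\mu J_\mu$. The Clifford relations read
\begin{equation}\label{eq:cliff}
J_\mu^*J_\nu+J_\nu^*J_\mu=J_\mu J_\nu^*+J_\nu J_\mu^*=2\delta_{\mu\nu}\Id .
\end{equation}

Let $\Omega=G\times(0,\infty)$, with points $(x,t,a)$, and identify $G$ with $\{a=0\}$. Write $\partial_0=\partial_a$ and $\partial_\alpha=\partial_{t_\alpha}$. The fields $X_i$ act at fixed $a$ and commute with every $\partial_\mu$. With $\dv F=\sum_iX_iF_i$, their commutators give
\begin{equation}\label{eq:skew}
\dv(B\nabla_Gv)=\tfrac12\tr(BJ_\beta)\,\partial_\beta v,\qquad
\dv(J_\alpha\nabla_Gv)=-b\,\partial_\alpha v,
\end{equation}
where $B$ is any constant skew-adjoint matrix.

We also use the flat coordinates $(x,w)$, where $w=(a+|x|^2/4,\,t)\in\R^{n+1}$. In these coordinates $\Omega=\{w_0>|x|^2/4\}$ and $\partial_\mu=\partial/\partial w_\mu$. The symbols $\nabla_x$ and $\Delta_x$ always refer to fixed $w$, so that $\nabla_G=\nabla_x+\frac12J_\mu x\,\partial_\mu$. For $y\in V$ define the constant coefficient operators
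\[
\cD=J_\mu^*\nabla_x\partial_\mu,\qquad
\Delta^y=\sum_i\Bigl(\partial_{x_i}+\tfrac12(J_\mu y)_i\partial_\mu\Bigr)^2
=\Delta_x+\ip y\cD+\tfrac14|y|^2\Delta_w .
\]
Thus $\Delta^y$ is a Laplacian along a family of parallel $m$-planes.

A continuous function $v$ on an open subset of $\Omega$ is \emph{admissible} if $\Delta^yv\geq0$ in distributions for all $y\in V$. Equivalently, $v$ is subharmonic on all these planes. Admissibility is preserved by sums, by maxima and by composition with convex increasing functions. Letting $|y|\to\infty$ shows that it implies $\Delta_wv\geq0$. Affine functions of $(x,w)$ and continuous subharmonic functions of $w$ are admissible. Let $\cA$ be the class of bounded continuous functions on $\overline\Omega$ that are admissible in $\Omega$.

The condition has a left-invariant form. Identify $(h,d,h')\in\R\times V\times\R$ with the polynomial $y\mapsto h+\ip yd+h'|y|^2/4$. The nonnegative polynomials form the closed convex cone
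\[
\cC=\{(h,d,h'):h\geq0,\ h'\geq0,\ \det(h,d,h')\geq0\},\qquad \det(h,d,h')=hh'-|d|^2 .
\]
By \eqref{eq:cliff}, the polynomial $y\mapsto(\Delta^{x+y}v)(x,w)$ corresponds to the triple
\[
\cH v=\bigl(\Delta_Gv-b\,\partial_0v,\ \ J_\mu^*\nabla_G\partial_\mu v,\ \ \Delta_wv\bigr).
\]
So $v$ is admissible exactly when $\cH v$ is a $\cC$-valued distribution, meaning that its pairing with each nonnegative test function lies in $\cC$. Such distributions are measures. In particular, admissibility is invariant under left translations of $G$, under shifts in $a$, and under the dilations $(g,a)\mapsto(\delta_\lambda g,\lambda^2a)$.

Now define
\[
\cL=\Delta_G+a\Delta_w=\Delta_x+\ip x\cD+w_0\Delta_w+b\,\partial_0 .
\]
This operator satisfies
\begin{equation}\label{eq:comm}
\Delta^y\cL=(\cL+2\partial_0)\Delta^y\qquad\text{for all }y\in V .
\end{equation}
Indeed, $[\Delta_w,\cL]=2\partial_0\Delta_w$. Next, $[\Delta_x,\cL]=2\ip{\nabla_x}{\cD}=2\partial_0\Delta_x$, because each $J_\alpha$ is skew-adjoint. Finally, $\nabla_x\Delta_w=J_\mu\partial_\mu\cD$ by \eqref{eq:cliff}, so
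\[
[\cD,\cL]=J_\mu^*\partial_\mu\cD+\nabla_x\Delta_w=(J_\mu^*+J_\mu)\partial_\mu\cD=2\partial_0\cD .
\]

For $c\in\{0,2\}$, let $P^c_\tau$ be the transition operators of the diffusion on $\overline\Omega$ given by
\[
\mathrm da=\sqrt{2a}\dd\mathsf b_0+c\dd\tau,\qquad \mathrm dx=\sqrt2\dd\mathsf B,\qquad
\mathrm dt_\alpha=\tfrac12\ip{J_\alpha x}{\mathrm dx}+\sqrt{2a}\dd\mathsf b_\alpha ,
\]
where $\mathsf B$ and the $\mathsf b_\mu$ are independent Brownian motions. The process $2a$ is a squared Bessel process of dimension $2c$ \cite[Chapter~XI]{RY}. The generator is $\cL+c\partial_0$, and all moments are finite. Write $P_\tau=P^0_\tau$. For $c=0$ the value $a=0$ is absorbing, so $P_\tau$ restricts on $G$ to the heat semigroup $e^{\tau\Delta_G}$.

\begin{lemma}\label{Lem3.1}
If $v\in\cA$, then $P_\tau v\in\cA$, and $P_\tau v(z)$ is jointly continuous in $\tau\geq0$ and $z\in\overline\Omega$.
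\end{lemma}

\begin{proof}
Work in flat coordinates. The generator lowers the degree of polynomials. On polynomials of degree at most $j$ it increases the $\ell^1$ norm of the coefficients by a factor at most $Cj^2$. By It\^o's formula, $P^c_\tau$ acts on polynomials by the terminating exponential series. For a monomial $f$ of degree $j$ this gives
\[
|P^c_\tau f(z)|\leq\sum_{i=0}^j\frac{(C\tau)^i}{i!}\Bigl(\frac{j!}{(j-i)!}\Bigr)^2(1+|z|)^j
\leq j!\,(1+C\tau)^j(1+|z|)^j .
\]
Hence the transition laws have an exponential moment, locally uniformly in $(\tau,z)$. Their moments are continuous in $(\tau,z)$, so the laws are weakly continuous. This proves the continuity assertion.

By \eqref{eq:comm}, $\Delta^yP_\tau=P^2_\tau\Delta^y$ on polynomials. Fix $0\leq\varphi\in C_c^\infty(\Omega)$ and define finite measures on $\overline\Omega$ by
\[
\mathfrak m_0(f)=\int_\Omega(P_\tau f)\,\Delta^y\varphi,\qquad \mathfrak m_2(f)=\int_\Omega(P^2_\tau f)\,\varphi .
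\]
The measure $\mathfrak m_2$ is positive, and $\mathfrak m_0(f)=\mathfrak m_2(\Delta^yf)$ for all polynomials $f$. Both measures have an exponential moment, so their Fourier transforms are real analytic. Comparing Taylor series at the origin gives $\mathfrak m_0=\Delta^y\mathfrak m_2$ as distributions on $\R^{m+n+1}$. Consequently $\mathfrak m_0(v)\geq0$ whenever $v$ is admissible, smooth near $\overline\Omega$, and has derivatives of polynomial growth.

For a general $v\in\cA$, these properties hold for
\[
v_\varepsilon(g,a)=\int v(\eta g,a+a')\,\phi_\varepsilon(\eta,a')\dd\eta\dd a',
\]
where $\phi_\varepsilon$ is a smooth probability density supported in $B_\varepsilon\times(\varepsilon,2\varepsilon)$. Dominated convergence gives $\mathfrak m_0(v)\geq0$. That is, $\Delta^yP_\tau v\geq0$.
\end{proof}

\subsection{The envelope of a bounded solution}

Let $u$ be a bounded solution. By \eqref{eq:deriv}, all its left-invariant derivatives are bounded. We call $v\in\cA$ a \emph{competitor} if $v\leq u$ on $G$, and define
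\[
A=\sup\{v:\ v\text{ is a competitor}\}.
\]
This construction commutes with rescalings. We have $0\leq A\leq\sup u$, where the upper bound is the maximum principle for $\Delta_x$ on the balls $\{|x|^2<4w_0\}$.

\begin{lemma}\label{Lem3.2}
The function $A$ belongs to $\cA$ and equals $u$ on $G$. Moreover,
\begin{equation}\label{eq:barrier}
A(g,a)\geq u(g)\bigl(1-Ca\,r(g)^{-2}\bigr),
\end{equation}
the function $A-C_u|t|^2$ is concave in $t$, and $A+C_ua^2$ is convex in $a$.
\end{lemma}

\begin{proof}
For \eqref{eq:barrier} we may take $g=e$ and $r(e)=1$. By \eqref{eq:deriv} there is a linear function $l(x,t)$, with coefficients bounded by $C$, such that
\[
u/u(e)\geq1+l-C(|x|^2+|t|^2)\quad\text{on }B_{1/2}.
\]
Let $c=1/(8n)$. On $\overline\Omega\cap\{|w|\leq c\}$ consider
\[
v=u(e)\bigl[1+l-\Lambda(w_0-nw_0^2+|t|^2)\bigr].
\]
This function is admissible, because $w_0-nw_0^2+|t|^2$ is harmonic in $w$. On this set $w_0-nw_0^2\geq w_0/2\geq\max\{|x|^2/8,w_0^2\}$. For a large constant $\Lambda\geq1/c$ we therefore have $v\leq u$ where $a=0$, and $v<0$ where $|w|=c$. So $\max\{v,0\}$, extended by zero, is a competitor. It gives $A(e,a)\geq u(e)(1-\Lambda a)$.

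For fixed $x$, every competitor is bounded and subharmonic in the half-space of the variables $(a,t)$. Hence $A$ is at most the Poisson integral of $u(x,\cdot)$. Together with \eqref{eq:barrier}, this shows that $A=u$ on $G$ and that $A(\cdot,a)\to u$ uniformly as $a\to0$.

To prove continuity in $\Omega$, let $u_j$ be rescalings of $u$ with parameters tending to $(1,e)$, and let $A_j$ be their envelopes. Then $|u_j-u|\leq M$ for some $M$, and $u_j\to u$ locally uniformly. The function $\psi_R=R^n|w+(R,0)|^{-n}$ lies in $\cA$ and takes values in $(0,1]$. The set $\{\psi_R\geq1/2\}$ is compact in $\overline\Omega$. Given $\varepsilon,R>0$, for large $j$ we have $|u_j-u|\leq\varepsilon+2M(1-\psi_R)$ on $G$. Subtracting the right side from competitors gives
\[
|A_j-A|\leq\varepsilon+2M(1-\psi_R)\quad\text{in }\Omega .
\]
Since $\psi_R\to1$ as $R\to\infty$, we get $A_j\to A$ pointwise. Translations and dilations act simply transitively on $\Omega$, so $A$ is continuous. The submean inequalities on planes pass to the supremum, and thus $A\in\cA$.

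For $\tau\in Z$, the function $\frac12[A(x,t+\tau,a)+A(x,t-\tau,a)]-C_u|\tau|^2$ is a competitor, so it is at most $A$. This proves the concavity statement. Finally, $\partial_0^2A=\Delta_wA-\Delta_tA\geq-C_u$.
\end{proof}

We write $A_\mu=\partial_\mu A$.

\begin{proposition}\label{Prop3.3}
We have $A\in W^{2,q}_{\rm loc}(\Omega)$ for all $q<\infty$, and almost everywhere in $\Omega$
\begin{equation}\label{eq:two}
-\cL A\geq\kappa A^p,\qquad \det\cH A=0 .
\end{equation}
Furthermore,
\begin{equation}\label{eq:mono}
bA_0\leq\Delta_GA\leq0,\qquad 0\leq A(g,a)\leq u(g).
\end{equation}
\end{proposition}

\begin{proof}
Since $A^p\in\cA$, Lemma~\ref{Lem3.1} shows that
\[
v=P_\tau A+\kappa\int_0^\tau P_s(A^p)\dd s
\]
belongs to $\cA$. On $G$ it equals $e^{\tau\Delta_G}u-\int_0^\tau e^{s\Delta_G}\Delta_Gu\dd s=u$. Hence $v\leq A$.

Let a smooth function $\phi$ touch $A$ from below at $z\in\Omega$. Since $A\geq0$, after multiplying by a cutoff we may assume that $\phi\in C_c^\infty(\Omega)$ and $\phi\leq A$ everywhere. Then
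\[
P_\tau\phi(z)-\phi(z)\leq-\kappa\int_0^\tau P_s(A^p)(z)\dd s .
\]
Dividing by $\tau$ and letting $\tau\to0$ gives $-\cL\phi(z)\geq\kappa A(z)^p$. So the first relation in \eqref{eq:two} holds in the viscosity sense. The operator $\cL$ is elliptic with smooth coefficients in $\Omega$, and $A^p$ is continuous. By \cite{Ishii}, the relation also holds in distributions.

Write $\cH A=(h,d,h')$. The nonnegative measures $h$ and $h'$ satisfy
\[
h+ah'=\cL A-bA_0\leq-bA_0 .
\]
The function $A_0$ is locally bounded in $\Omega$, because $A$ is bounded and semiconvex in $a$. Hence $h$ and $h'$ are locally bounded, and so is $d$. Therefore $(\Delta_x+\Delta_w)A\in L^\infty_{\rm loc}$, and $A\in W^{2,q}_{\rm loc}$. The inequalities $0\leq h\leq-bA_0$ give the first part of \eqref{eq:mono}. They also give $A_0\leq0$, and hence the second part.

At almost every $z\in\Omega$, the function $A$ has a second order Taylor polynomial $\Pi$ in flat coordinates, formed with its weak derivatives \cite{CZ}. Suppose that $\det\cH A(z)>0$ at such a point. Then $\cH A(z)$ is interior to $\cC$. For small $\varepsilon>0$ the quadratic polynomial
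\[
\Pi'=\Pi-\varepsilon|\cdot-z|^2+\varepsilon\delta^2/2
\]
is therefore admissible. For small $\delta$ it lies below $A$ on the Euclidean sphere of radius $\delta$ about $z$, while $\Pi'(z)>A(z)$. Replacing $A$ by $\max\{A,\Pi'\}$ inside this sphere gives a competitor that exceeds $A$ at $z$. This is impossible.
\end{proof}

We record the behavior of $A$ as $a\downarrow0$. By semiconvexity in $a$, \eqref{eq:barrier} and \eqref{eq:mono}, the derivative $A_0$ is bounded for $0<a\leq1$ and converges pointwise to the one-sided derivative at $a=0$. Then $\Delta_GA$ is bounded there by \eqref{eq:mono}. Since $A(\cdot,a)\to u$ uniformly, we obtain
\begin{equation}\label{eq:traces}
A_\alpha\to\partial_\alpha u\ \text{ uniformly},\qquad
\Delta_GA\overset{*}{\rightharpoonup}\Delta_Gu\ \text{ in }L^\infty,\qquad
\nabla_GA\to\nabla_Gu\ \text{ in }L^2_{\rm loc}.
\end{equation}
The first limit uses semiconcavity in $t$. The third follows by testing $\Delta_G(A-u)$ against a cutoff of $A-u$. Define $\zeta:G\to\R^{n+1}$ by
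\[
\zeta_0=-\frac1k\lim_{a\downarrow0}A_0(\cdot,a),\qquad \zeta_\alpha=-\frac1k\partial_\alpha u .
\]
By \eqref{eq:deriv} and \eqref{eq:barrier},
\begin{equation}\label{eq:zeta}
|\zeta|\leq Cu\,r^{-2}.
\end{equation}

\section{The defect}\label{Sec4}

\subsection{A differential inequality on the group}

We keep the bounded solution $u$ and put
\begin{equation}\label{eq:defs}
\sigma=\frac\zeta{u^p},\qquad Y=\nabla_G\log u^p,\qquad
\xi=\frac1\ell J_\sigma^*Y,\qquad W_\mu=\nabla_G\sigma_\mu+J_\mu\xi .
\end{equation}
Let $\Theta=|\sigma|^2-2\sigma_0$. The \emph{defect} of $u$ is
\[
\fd=u^{p+1}\Bigl(\sum_\mu|W_\mu|^2+\vartheta|\xi|^2\Bigr),\qquad
\vartheta=\ell-\frac{(p-1)\ell^2}{2p}=\frac{k\ell}{2p}(p_*-p)\geq0 .
\]
Under a rescaling, $\sigma$ becomes $\sigma(\eta\delta_\lambda\cdot)$ and $\fd$ becomes $\lambda^N\fd(\eta\delta_\lambda\cdot)$.

Let $L_u=\Delta_G+p\kappa u^{p-1}$ be the linearized operator. By \eqref{eq:main},
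\begin{equation}\label{eq:N}
L_u(u^p\varphi)=u^p\cN\varphi,\qquad
\cN=\Delta_G+2\ip Y{\nabla_G}+\frac{p-1}p|Y|^2 .
\end{equation}
Differentiating \eqref{eq:main} in $t_\alpha$ gives $\cN\sigma_\alpha=0$.

\begin{proposition}\label{Prop4.1}
We have $\sigma_0\geq1$ almost everywhere and $\nabla_G\sigma_0\in L^2_{\rm loc}$. In distributions on $G$,
\begin{equation}\label{eq:sub}
u\,L_u(u^p\Theta)\geq2\fd .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:two} and \eqref{eq:main},
\[
\Delta_wA\leq-\Delta_G\frac{A-u}a-\kappa\frac{A^p-u^p}a .
\]
Increasing the last entry of a triple preserves $\cC$. So we may substitute the right side for $\Delta_wA$ in $\cH A$. The resulting triple converges in distributions on $G$ as $a\downarrow0$, because $A_0$ and $(A-u)/a$ converge boundedly to $-k\zeta_0$. Its limit is
\[
k\bigl(b(\zeta_0-u^p),\ -J_\mu^*\nabla_G\zeta_\mu,\ L_u\zeta_0\bigr).
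\]
Dividing by $ku^p$, we find that
\begin{equation}\label{eq:triple}
\bigl(b(\sigma_0-1),\ -J_\mu^*\nabla_G\sigma_\mu-\ell\xi,\ \cN\sigma_0\bigr)\quad\text{is $\cC$-valued}.
\end{equation}
In particular, $\sigma_0\geq1$ and $\Delta_G\zeta_0\geq-C_u$.

We mollify by averaging left translates. This commutes with the $X_i$ and preserves $\cC$-valued distributions. The mollifications $\zeta_0^\varepsilon$ are nonnegative and uniformly bounded, so $2|\nabla_G\zeta_0^\varepsilon|^2\leq\Delta_G(\zeta_0^\varepsilon)^2+C_u$. Testing with a cutoff shows that $\nabla_G\zeta_0$ and $\nabla_G\sigma_0$ lie in $L^2_{\rm loc}$.

Now mollify \eqref{eq:triple} and use $\det\geq0$, together with the identity
\[
(\sigma_0^\varepsilon-1)\Delta_G\sigma_0^\varepsilon=\tfrac12\Delta_G(\sigma_0^\varepsilon-1)^2-|\nabla_G\sigma_0^\varepsilon|^2 .
\]
All first order and zeroth order terms converge in $L^2_{\rm loc}$. In the limit,
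\[
\tfrac12\Delta_G(\sigma_0-1)^2-|\nabla_G\sigma_0|^2+(\sigma_0-1)(\cN-\Delta_G)\sigma_0
\geq\frac1b\bigl|J_\mu^*\nabla_G\sigma_\mu+\ell\xi\bigr|^2 .
\]
Add the identity $\sigma_\alpha\cN\sigma_\alpha=0$ and use $|\sigma|^2|Y|^2=\ell^2|\xi|^2$. This gives
\begin{equation}\label{eq:presq}
\tfrac12\cN\Theta\geq\sum_\mu|\nabla_G\sigma_\mu|^2+\frac1b\bigl|J_\mu^*\nabla_G\sigma_\mu+\ell\xi\bigr|^2-\frac{(p-1)\ell^2}{2p}|\xi|^2 .
\end{equation}
Put $W=J_\mu^*W_\mu$. Since $\ell=b+n+1$,
\[
\sum_\mu|\nabla_G\sigma_\mu|^2=\sum_\mu|W_\mu|^2-2\ip W\xi+(n+1)|\xi|^2,\qquad
J_\mu^*\nabla_G\sigma_\mu+\ell\xi=W+b\xi .
\]
The terms $\ip W\xi$ cancel. The right side of \eqref{eq:presq} is therefore
\[
\sum_\mu|W_\mu|^2+\frac1b|W|^2+\vartheta|\xi|^2 .
\]
In view of \eqref{eq:N}, this proves \eqref{eq:sub}.
\end{proof}

\subsection{The integral estimate}

Fix a smooth cutoff with values in $[0,1]$, supported in $B_2$ and equal to one on $B_1$. Let $\Phi_R$ be its dilate supported in $B_{2R}$. Likewise, let $\chi_R(a)=\chi(a/R^2)$, where the cutoff $\chi$ equals one on $[0,1]$ and vanishes on $[2,\infty)$. Put $\Psi_R=\Phi_R\chi_R$.

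\begin{lemma}\label{Lem4.2}
For every $R>0$,
\[
\Bigl|\int_G\Phi_R\,u^{2p}\Theta\Bigr|\leq C\int_{B_{4R}}\bigl(R^{-1}|\zeta||\nabla_Gu|+R^{-2}u|\zeta|+R^{-4}u^2\bigr).
\]
\end{lemma}

\begin{proof}
We first write the determinant as a divergence. Suppose for the moment that $A$ is any smooth function, with $\cH A=(h,d,h')$. The trace $\tr(J_\alpha J_\beta J_{\beta'})$ is antisymmetric in $\beta,\beta'$. Hence \eqref{eq:skew} gives
\[
\dv(J_\mu d)=\partial_\mu h+b\,\delta_{\mu0}h' .
\]
Consequently,
\[
\det\cH A=\partial_\mu(A_\mu h)-\dv(A_\mu J_\mu d)+bA_0h' .
\]
We have $A_0h'=\partial_\mu(A_0A_\mu)-\frac12\partial_0|\nabla_wA|^2$. Moreover, $J_\mu J_\nu^*=-J_\nu J_\mu^*$ for $\mu\neq\nu$. Therefore
\begin{equation}\label{eq:null}
\det\cH A=\partial_\mu(A_\mu\Delta_GA)-\tfrac12(\Delta_G+b\,\partial_0)|\nabla_wA|^2
-\sum_{\mu\neq\nu}\partial_\nu\dv\bigl(A_\mu J_\mu J_\nu^*\nabla_GA\bigr).
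\end{equation}
By approximation, \eqref{eq:null} holds in distributions for functions in $W^{2,2}_{\rm loc}$. For the envelope, its left side vanishes.

Test \eqref{eq:null} with $\Psi_R(1-\chi_\varepsilon)$ and let $\varepsilon\to0$. By \eqref{eq:traces} and the bounded convergence of $A_0$, the terms containing $\chi_\varepsilon'$ converge to
\[
\int_G\Phi_R\Bigl(k\zeta_0\Delta_Gu+\frac{bk^2}2|\zeta|^2\Bigr)+k\int_G\zeta_\alpha\ip{\nabla_G\Phi_R}{J_\alpha\nabla_Gu}.
\]
By \eqref{eq:main}, the first integral equals $\frac12bk^2\int\Phi_Ru^{2p}\Theta$. The second is bounded by $CR^{-1}\int_{B_{2R}}|\zeta||\nabla_Gu|$. Since $|\Delta_GA|\leq b|A_0|$, all remaining terms are bounded by
\begin{equation}\label{eq:bulk}
C\int_\Omega\Psi_{2R}\bigl(R^{-2}|\nabla_wA|^2+R^{-4}|\nabla_GA|^2\bigr).
\end{equation}

Because $A$ is nonnegative and admissible,
\[
2|\nabla_wA|^2\leq\Delta_w(A^2),\qquad 2|\nabla_GA|^2\leq(\Delta_G-b\,\partial_0)(A^2).
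\]
Integrate these inequalities against $\Psi_{2R}$ and use $A\leq u$. We obtain
\[
\int_\Omega\Psi_{2R}|\nabla_wA|^2\leq C\int_{B_{4R}}\bigl(u\zeta_0+R^{-2}u^2\bigr),\qquad
\int_\Omega\Psi_{2R}|\nabla_GA|^2\leq C\int_{B_{4R}}u^2 .
\]
Inserting these bounds in \eqref{eq:bulk} completes the proof.
\end{proof}

\begin{proposition}\label{Prop4.3}
For every $\varepsilon>0$ there is $C_\varepsilon$ such that every bounded solution satisfies
\[
\int_{B_R}\fd\leq\varepsilon\int_{B_{4R}}r^{-N}+C_\varepsilon R^{Q-N}\qquad\text{for all }R>0 .
\]
\end{proposition}

\begin{proof}
Test \eqref{eq:sub} with $\Phi_R$. Since $L_uu=(p-1)\kappa u^p$,
\[
2\int_G\Phi_R\,\fd\leq(p-1)\kappa\int_G\Phi_Ru^{2p}\Theta
+\int_Gu^p\Theta\bigl(2\ip{\nabla_Gu}{\nabla_G\Phi_R}+u\Delta_G\Phi_R\bigr).
\]
We have $|\Theta|\leq|\sigma|^2$, because $\sigma_0\geq1$. From \eqref{eq:deriv}, \eqref{eq:zeta}, $u\leq r^{-\gamma}$ and $p\leq3$ we get
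\[
|\nabla_Gu|\leq Cur^{-1},\qquad u^2\leq r^{4-N},\qquad
u^{p+1}|\Theta|\leq Cu^{3-p}r^{-4}\leq Cr^{2-N}.
\]
With Lemma~\ref{Lem4.2}, this yields
\[
\int_{B_R}\fd\leq C\int_{B_{4R}}\bigl(R^{-1}r^{1-N}+R^{-2}r^{2-N}+R^{-4}r^{4-N}\bigr).
\]
Since $N\geq6$, Young's inequality finishes the proof.
\end{proof}

\subsection{Vanishing defect}

In the next lemma, $\sigma_0$ need not come from an envelope.

\begin{lemma}\label{Lem4.4}
Let $p=p_*$, let $u$ be a solution, and put $\sigma_\alpha=-\partial_\alpha u/(ku^p)$. Suppose that for some $\sigma_0\in L^\infty_{\rm loc}(G)$ with $\sigma_0\geq1$, all the distributions $W_\mu$ in \eqref{eq:defs} vanish. Then $u\in\cM$.
\end{lemma}

\begin{proof}
The hypothesis says that $\nabla_G\sigma_\mu=J_\mu\nabla_G\sigma_0=-J_\mu\xi$. In particular, $\nabla_G\sigma_0=J_1^*\nabla_G\sigma_1$ is smooth, and hence so is $\sigma_0$. Also,
\[
\nabla_G|\sigma|^2=-2J_\sigma\xi=-\frac2\ell|\sigma|^2Y .
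\]
Thus $u$ is a constant multiple of $|\sigma|^{-k}$. After a dilation we may assume that $u=|\sigma|^{-k}$. Since $\ip{\nabla_G\sigma_\mu}{\nabla_G\sigma_\nu}=\delta_{\mu\nu}|\nabla_G\sigma_0|^2$, equation \eqref{eq:main} and the definition of $\sigma_\alpha$ become
\begin{equation}\label{eq:rigid}
\sigma_\mu\Delta_G\sigma_\mu=b\bigl(1+|\nabla_G\sigma_0|^2\bigr),\qquad \sigma_\alpha=\sigma_\mu\partial_\alpha\sigma_\mu .
\end{equation}

We have $\ip Y{\nabla_G\sigma_\alpha}=-\sigma_\alpha|Y|^2/\ell$ and $(p-1)/p=2/\ell$. So $\cN\sigma_\alpha=0$ reduces to $\Delta_G\sigma_\alpha=0$. By \eqref{eq:skew}, $\Delta_G\sigma_\alpha=-b\,\partial_\alpha\sigma_0$. Hence $\sigma_0$ depends only on $x$. By the first equation in \eqref{eq:rigid}, it is not constant.

Next, $\nabla_G\partial_\alpha\sigma_\beta=J_\beta\nabla_G\partial_\alpha\sigma_0=0$, so $c_{\alpha\beta}=\partial_\alpha\sigma_\beta$ is constant. The second equation in \eqref{eq:rigid} gives $\sigma_\alpha=c_{\alpha\beta}\sigma_\beta$. The vectors $\nabla_G\sigma_\beta$ are independent wherever $\nabla_G\sigma_0\neq0$, and therefore $c_{\alpha\beta}=\delta_{\alpha\beta}$. Now \eqref{eq:skew} and \eqref{eq:rigid} give
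\[
\Delta_G\sigma_0=-\dv(J_1\nabla_G\sigma_1)=b,\qquad \sigma_0=1+|\nabla_G\sigma_0|^2 .
\]

These are Euclidean equations on $V$. Taking the Laplacian of the second shows that $|\nabla^2\sigma_0|^2=m/4$, while $\tr\nabla^2\sigma_0=m/2$. This is the equality case of the Cauchy-Schwarz inequality, so $\nabla^2\sigma_0=\Id/2$. After a left translation, $\sigma_0=1+|x|^2/4$. Then $\nabla_G(\sigma_\alpha-t_\alpha)=0$, and a central translation gives $\sigma_\alpha=t_\alpha$. Thus $|\sigma|^2=D$ and $u=U$.
\end{proof}

\section{Classification and global stability}\label{Sec5}

Call a solution \emph{exceptional} if $p<p_*$, or if $p=p_*$ and it does not belong to $\cM$. This property is invariant under rescalings. We have to show that no exceptional solution exists.

\begin{lemma}\label{Lem5.1}
There is $\Lambda=\Lambda(G,p)$ such that every bounded exceptional solution satisfies
\[
\int_{B_{\Lambda r(g)}(g)}\fd^{Q/N}\geq\Lambda^{-1}\qquad\text{for all }g\in G .
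\]
\end{lemma}

\begin{proof}
The integral is invariant under rescalings. If the lemma fails, there are bounded exceptional solutions $u_j$ with $r(e)=1$ whose defects satisfy $\int_{B_j}\fd_j^{Q/N}<1/j$. The normalization implies $\sup_{B_2}u_j>2^{-\gamma}$. Replace $u_j$ by the rescalings in Lemma~\ref{Lem2.1}(ii). Along a subsequence, $u_j\to u$ in $C^\infty_{\rm loc}$ for a solution $u$, and $\fd_j^{Q/N}\to0$ in $L^1_{\rm loc}$.

Suppose that $p<p_*$. Then $\vartheta>0$, and $|\sigma|\geq1$ gives $\fd_j\geq C^{-1}u_j^{p-1}|\nabla_Gu_j|^2$. So $u$ is a positive constant, which contradicts \eqref{eq:main}.

Suppose that $p=p_*$. Then $2Q/N=2Q/(Q+2)>1$, so the fields $W_\mu$ of $u_j$ tend to zero in $L^1_{\rm loc}$. The length scale of $u_j$ is at least $1/2$ on $B_{R_j-1}$. By \eqref{eq:zeta}, the functions $\sigma_0$ of $u_j$ are locally uniformly bounded. A subsequence converges weak-$*$ in $L^\infty_{\rm loc}$, and the limit is at least one. Since $W_\mu$ is linear in $\sigma$, Lemma~\ref{Lem4.4} applies to $u$ and gives $u\in\cM$. By Proposition~\ref{Prop2.2}, $u_j\in\cM$ for large $j$. This is a contradiction.
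\end{proof}

\begin{proof}[Proof of Theorems~\ref{Thm1.1} and~\ref{Thm1.2}]
Suppose first that $u$ is a bounded exceptional solution. Put
\[
I(R)=\int_{B_R}r^{-N}.
\]
This function is positive and nondecreasing, and $I(R)\leq C_uR^Q$.

Let $\mathsf M$ be the Hardy-Littlewood maximal operator on $G$. If $g\in B_R$ and $\Lambda r(g)\leq R$, Lemma~\ref{Lem5.1} gives
\[
r(g)^{-Q}\leq C\,\mathsf M\bigl(\mathbf 1_{B_{2R}}\fd^{Q/N}\bigr)(g).
\]
The other points of $B_R$ contribute at most $CR^{Q-N}$ to $I(R)$. Since $N>Q$, the operator $\mathsf M$ is bounded on $L^{N/Q}(G)$ \cite{FS}. Hence
\[
I(R)\leq C\int_{B_{2R}}\fd+CR^{Q-N}.
\]
Apply Proposition~\ref{Prop4.3} with $\varepsilon$ small enough. We obtain
\[
I(R)\leq8^{-Q-1}I(8R)+CR^{Q-N}\qquad\text{for all }R>0 .
\]
Iterate this inequality. Since $8^{-(Q+1)i}I(8^iR)\to0$ as $i\to\infty$, it follows that $I(R)\leq CR^{Q-N}$. Thus $I(R)\to0$ as $R\to\infty$, which is impossible for a positive nondecreasing function. So no bounded solution is exceptional.

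Now let $u$ be any solution, and apply Lemma~\ref{Lem2.1}(ii) to the constant sequence $u_j=u$. Some rescalings of $u$ converge to a bounded solution. By the first part, $p=p_*$ and the limit lies in $\cM$. By Proposition~\ref{Prop2.2}, one of the rescalings lies in $\cM$. Hence $u\in\cM$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor1.3}]
A nonnegative weak solution in $\dS(G)$ is bounded \cite{GV00}. If it is nonzero, it is positive and smooth by the Harnack inequality and interior regularity. Theorem~\ref{Thm1.1} gives the first assertion.

For the second, recall that $U$ is an extremal \cite{QYang} and that $\cE(U)=\kappa\norm U_{2^*}^{2^*}$. The sharp inequality can therefore be written as
\begin{equation}\label{eq:sharp}
\kappa\norm v_{2^*}^{2^*}\leq\bigl(\cE(v)/\cE(U)\bigr)^{2/(Q-2)}\cE(v).
\end{equation}
If the estimate fails, there are $u_j$ with $\cE(u_j)\leq E$ for which the ratio of $\norm{\cF(u_j)}$ to the distance tends to zero. In particular, $\cF(u_j)\to0$.

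Suppose that $\norm{u_j}_{2^*}\to0$ along a subsequence. Testing with $u_j$ gives $\norm{\cF(u_j)}\geq\frac12\norm{u_j}_{\dS}$ for large $j$, a contradiction. So for a small fixed $\delta>0$ we can rescale to achieve
\[
\int_{B_1}|u_j|^{2^*}=\sup_{g\in G}\int_{B_1(g)}|u_j|^{2^*}=\delta .
\]
Pass to a subsequence converging to some $u$ weakly, in $L^2_{\rm loc}$ and almost everywhere. Then $\cF(u)=0$. If $u=0$, test with $\varphi^2u_j$, where $\varphi$ is a cutoff supported in a unit ball. This gives
\[
\cE(\varphi u_j)\leq\kappa\delta^{2/Q}\norm{\varphi u_j}_{2^*}^2+o(1).
\]
For $\kappa\delta^{2/Q}<S_G$ it follows that $u_j\to0$ in $L^{2^*}_{\rm loc}$, contrary to the normalization. Thus $u\neq0$.

Test $\cF(u)=0$ with the positive and negative parts of $u$. By \eqref{eq:sharp}, each nonzero part has energy at least $\cE(U)$. Since $\cE(u)<2\cE(U)$, the function $u$ has one sign, and so $u\in\cM\cup(-\cM)$. For $v_j=u_j-u$, the Brezis-Lieb lemma \cite{BL} gives
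\[
\cE(v_j)=\kappa\norm{v_j}_{2^*}^{2^*}+o(1),\qquad \limsup_j\cE(v_j)\leq E-\cE(U)<\cE(U).
\]
By \eqref{eq:sharp}, $v_j\to0$ in $\dS(G)$. Then \eqref{eq:localres} applies to $u_j$ or to $-u_j$ for large $j$, which contradicts the choice of the sequence.
\end{proof}

The second problem raised in \cite{ZYang}, on attainment of the optimal Bianchi-Egnell constant, is not addressed here.

\begingroup
\small
\begin{thebibliography}{99}

\bibitem{BT} E.~Bedford and B.~A.~Taylor, The Dirichlet problem for a complex Monge-Amp\`ere equation, \emph{Invent. Math.} 37 (1976).

\bibitem{BLU} A.~Bonfiglioli, E.~Lanconelli and F.~Uguzzoni, \emph{Stratified Lie Groups and Potential Theory for their Sub-Laplacians}, Springer, 2007.

\bibitem{BL} H.~Brezis and E.~Lieb, A relation between pointwise convergence of functions and convergence of functionals, \emph{Proc. Amer. Math. Soc.} 88 (1983).

\bibitem{CGS} L.~Caffarelli, B.~Gidas and J.~Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, \emph{Comm. Pure Appl. Math.} 42 (1989).

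\bibitem{CZ} A.~P.~Calder\'on and A.~Zygmund, Local properties of solutions of elliptic partial differential equations, \emph{Studia Math.} 20 (1961).

\bibitem{CLMR} G.~Catino, Y.~Y.~Li, D.~D.~Monticelli and A.~Roncoroni, A Liouville theorem in the Heisenberg group, arXiv:2310.10469.

\bibitem{CGL} G.~Citti, N.~Garofalo and E.~Lanconelli, Harnack's inequality for sum of squares of vector fields plus a potential, \emph{Amer. J. Math.} 115 (1993).

\bibitem{Cygan} J.~Cygan, Subadditivity of homogeneous norms on certain nilpotent Lie groups, \emph{Proc. Amer. Math. Soc.} 83 (1981).

\bibitem{Folland} G.~B.~Folland, Subelliptic estimates and function spaces on nilpotent Lie groups, \emph{Ark. Mat.} 13 (1975).

\bibitem{FS} G.~B.~Folland and E.~M.~Stein, \emph{Hardy Spaces on Homogeneous Groups}, Princeton University Press, 1982.

\bibitem{GV00} N.~Garofalo and D.~Vassilev, Regularity near the characteristic set in the non-linear Dirichlet problem and conformal geometry of sub-Laplacians on Carnot groups, \emph{Math. Ann.} 318 (2000).

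\bibitem{GV01} N.~Garofalo and D.~Vassilev, Symmetry properties of positive entire solutions of Yamabe-type equations on groups of Heisenberg type, \emph{Duke Math. J.} 106 (2001).

\bibitem{GS} B.~Gidas and J.~Spruck, Global and local behavior of positive solutions of nonlinear elliptic equations, \emph{Comm. Pure Appl. Math.} 34 (1981).

\bibitem{HL} F.~R.~Harvey and H.~B.~Lawson, Dirichlet duality and the nonlinear Dirichlet problem, \emph{Comm. Pure Appl. Math.} 62 (2009).

\bibitem{Ishii} H.~Ishii, On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions, \emph{Funkcial. Ekvac.} 38 (1995).

\bibitem{IMV10} S.~Ivanov, I.~Minchev and D.~Vassilev, Extremals for the Sobolev inequality on the seven-dimensional quaternionic Heisenberg group and the quaternionic contact Yamabe problem, \emph{J. Eur. Math. Soc.} 12 (2010).

\bibitem{IMV23} S.~Ivanov, I.~Minchev and D.~Vassilev, Solution of the qc Yamabe equation on a 3-Sasakian manifold and the quaternionic Heisenberg group, \emph{Anal. PDE} 16 (2023).

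\bibitem{JL} D.~Jerison and J.~M.~Lee, Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem, \emph{J. Amer. Math. Soc.} 1 (1988).

\bibitem{Kaplan} A.~Kaplan, Fundamental solutions for a class of hypoelliptic PDE generated by composition of quadratic forms, \emph{Trans. Amer. Math. Soc.} 258 (1980).

\bibitem{Li} J.~Li, Classification of positive entire solutions of the CR Yamabe equation on the Heisenberg group, arXiv:2608.10642.

\bibitem{LiShi} J.~Li and B.~Shi, Positive entire solutions of Yamabe equations on the quaternionic Heisenberg group, arXiv:2612.19819.

\bibitem{LiaoZhou} Y.~Liao and N.~Zhou, Global classification and asymptotics for the CR Yamabe equation with an isolated singularity, arXiv:2612.26787.

\bibitem{Lin} D.~Lin, Classification of finite energy positive solutions to Yamabe-type equation on the fifteen dimensional octonionic Heisenberg group, arXiv:2609.17072.

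\bibitem{MaOu} X.-N.~Ma and Q.~Ou, Liouville theorem for a class semilinear elliptic problem on Heisenberg group, arXiv:2011.07749.

\bibitem{RY} D.~Revuz and M.~Yor, \emph{Continuous Martingales and Brownian Motion}, third edition, Springer, 1999.

\bibitem{XuYang} M.~Xu and H.~Yang, Isolated singularities of the CR Yamabe equation on the Heisenberg group II, arXiv:2612.32904.

\bibitem{QYang} Q.~Yang, The optimal constant in the $L^2$ Folland-Stein inequality on the H-type group, \emph{J. Funct. Anal.} 286 (2024).

\bibitem{ZYang} Z.~Yang, Extremals and stability for the Folland-Stein inequality on H-type groups, arXiv:2609.30531.

\end{thebibliography}
\endgroup
\end{document}
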